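# An unforced steady Navier–Stokes flow with an almost critical point singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a nonzero finite-energy solution of the stationary Navier–Stokes equations on all of $\mathbb R^3$, with no force, which is smooth away from the origin and satisfies $|U(x)|\le C_\delta|x|^{-1-\delta}$ for every $\delta\in(0,1]$. It lies in $L^q$ for all $3/2<q<3$ and in $H^s$ for all $s<1/2$. Hence the critical exponents in the theory of point singularities are sharp even when the singularity exerts no force, for both the Navier–Stokes and the MHD equations. The proof rests on a large-data a priori estimate for a pair of opposite jets.

## 1. Introduction

Consider the stationary Navier–Stokes equations in three dimensions,
$$-\Delta u+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0. \tag{NS}$$

**Known results.** Following Dyer–Edmunds, Shapiro and Choe–Kim, Kim and Kozono [KK] proved that a smooth solution in a punctured ball extends smoothly to the centre if $u\in L^3$ or $u=o(|x|^{-1})$. The Landau solutions show that this is sharp in the punctured ball. However, they do not solve (NS) across the origin, since they are driven by a point force $b\delta_0$ with $b\neq0$.

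The central question is whether the force determines the singularity, and in particular whether a singularity can exist without a force. Šverák [Sv] proved that the Landau solutions are the only $(-1)$-homogeneous solutions smooth in $\mathbb R^3\setminus\{0\}$. He conjectured the same under the bound $|u|\le C|x|^{-1}$. Miura and Tsai [MT] proved this for small $C$, and showed that a small singularity is, to leading order, the Landau solution with the same force. Zhang, Wang and Wang [ZWW] extended these results to MHD. For large $C$, both Šverák's conjecture and the regularity of unforced solutions are open; see [Ts, SZ].

Singular unforced steady solutions have been built by oscillatory constructions. Luo [Lu] obtained $L^2$ solutions in dimensions $d\ge4$. Cheskidov–Hou [CH] and Fujii [Fu] obtained solutions in Besov spaces of negative order. Zhao [Zh] recently reached $L^2(\mathbb R^3)$. Potential flows have isolated singularities, but are not locally square integrable. To my knowledge, no singular unforced solution in three dimensions was known to lie in $L^q$ for any $q>2$, and no finite-energy one was known to have an isolated singularity.

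**New result.** We close the whole gap below the critical exponent.

**Theorem 1.** There is a pair $(U,P)$, smooth in $\mathbb R^3\setminus\{0\}$, with the following properties.

1. It solves (NS) in $\mathcal D'(\mathbb R^3)$, and $\|U\|_{L^2}=1$.
2. For all $j\ge0$, $0<\delta\le1$ and $x\ne0$,
$$|\nabla^jU(x)|+|x|\,|\nabla^jP(x)|\le C_{j,\delta}\,|x|^{-1-j-\delta}.$$
3. $\limsup_{x\to0}|x||U(x)|=\infty$.

The field $U$ is axisymmetric without swirl.

A dyadic decomposition gives $U\in L^q$ for $3/2<q<3$, $\nabla U\in L^q$ for $1<q<3/2$, and $U\in H^s$ for $s<1/2$. So the $L^3$ regularity criterion for unforced solutions fails in every $L^q$ with $q<3$, even when there is only one singular point.

Moreover, for any $\eta>0$ and $\delta\in(0,1]$, the solution $\lambda U(\lambda x)$ is bounded by $\eta|x|^{-1-\delta}$ when $\lambda$ is large. Its force is zero, yet it is more singular than every Landau solution. With zero magnetic field it also solves the MHD system and satisfies the vanishing condition of [ZWW]. Thus the asymptotic and Liouville theorems of [MT, ZWW], and both conjectures above, become false if $|x|^{-1}$ is replaced by $|x|^{-1-\delta}$, however small the constant. By part 3, the endpoint conjectures themselves are not settled here.

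**Corollary 2.** The unforced Navier–Stokes initial value problem with datum $U$ has two distinct distributional solutions that belong to $C([0,\infty);H^s(\mathbb R^3))$ for every $s<1/2$.

Uniqueness holds in $C_tL^3\supset C_tH^{1/2}$ [FLT]. Buckmaster and Vicol [BV] proved non-uniqueness on the torus for some small $s>0$. Non-uniqueness in $C_tL^q$ with $q<3$, even among Leray–Hopf solutions, follows from the recent preprint [HQSZ]; see also [HWY]. The corollary reaches the critical threshold by an independent route, without convex integration or computer assistance.

**Idea of the proof.** We drive two opposite jets by a force supported at scale $\varepsilon$, normalize the kinetic energy, and let $\varepsilon\to0$. The jets lose momentum only through the fluid they entrain. If this loss is slow, their momentum flux grows only slowly towards the origin, and the energy cannot concentrate there. Slow loss of momentum in jets was derived formally by Schneider [Sc].

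Section 4 bounds the entrainment by a quantitative form of the Prandtl–Batchelor principle [Ba], using level-set arguments in the spirit of [KPR]. Section 5 converts this into an energy bound by a virial identity.

## 2. Setting

Write $x=(x',z)$, $\rho=|x'|$, $r=|x|$, $\Pi=\{z=0\}$ and $Q=\{(\rho,z):\rho>0,\ z>0\}$. Subsets of $Q$ are identified with solids of revolution. Integrals are with respect to $dx=2\pi\rho\,d\rho\,dz$ unless indicated, and integrals over $\Pi$ are with respect to area. Put
$$e(R)=R^{-1}\int_{B_R}|u|^2 .$$
The scaling $u_\lambda(x)=\lambda u(\lambda x)$ replaces $e(R)$ by $e(\lambda R)$.

Call $u=u^\rho e_\rho+u^ze_z$ *symmetric* if it is axisymmetric, $u^\rho$ is even in $z$ and $u^z$ is odd in $z$. Define
$$\psi=\int_0^\rho t\,u^z(t,z)\,dt,\qquad g=\psi/\rho^2 .$$
Since $2g$ is the mean of $u^z$ over a horizontal disc, Hardy's inequality in the variable $\rho^2$ gives
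$$\|g\|_{L^2(B_R)}\le\|u\|_{L^2(B_R)}. \tag{2.1}$$

Set $\Delta_*=\Delta-\frac2\rho\partial_\rho$ and $\Delta_5=\Delta+\frac2\rho\partial_\rho$. The latter is the Laplacian of $\mathbb R^4\times\mathbb R$ acting on functions of $(\rho,z)$. If $u$ is smooth, symmetric and divergence free, write $\omega=\operatorname{curl}u=\rho\,\Omega\,e_\theta$. Then
$$u^\rho=-\psi_z/\rho,\qquad u^z=\psi_\rho/\rho,\qquad -\Delta_*\psi=\rho^2\Omega,\qquad-\Delta_5g=\Omega .$$
For axisymmetric $f$, the equation
$$-\Delta u+\operatorname{div}(u\otimes u)+\nabla p=fe_z \tag{2.2}$$
holds for some $p$ if and only if
$$u\cdot\nabla\Omega-\Delta_5\Omega=S,\qquad S:=-f_\rho/\rho. \tag{2.3}$$

**Definition.** An *$\varepsilon$-flow* is a smooth, symmetric, divergence-free solution $u\in L^2(\mathbb R^3)$ of (2.2) such that:

- $f$ is smooth, axisymmetric, odd in $z$, and supported in the closed balls of radius $\varepsilon/2$ about $\pm\varepsilon e_z$;
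- $\psi>0$, $\Omega>0$ and $S\ge0$ in $Q$;
- $S=0$ wherever $\psi>r$.

In particular $zf\ge0$. If $u$ is an $\varepsilon$-flow, then $u_\lambda$ is an $(\varepsilon/\lambda)$-flow.

We need the standard interior estimate, with polynomial dependence on the energy.

**Lemma 3.** Let $u$ be a smooth steady Navier–Stokes flow in $\overline{B_1}$ with force $F$, and let $N=\|u\|_{L^2(B_1)}+\|F\|_\infty$. Then $|u|\le CN(1+N)^{m_0}$ in $B_{1/2}$. If $F=0$, then $|\nabla^ju|\le C_jN(1+N)^{m_j}$ there for every $j$. The constants and exponents depend only on $j$.

*Proof.* Let $3/4\le t<t'\le1$, and let $\zeta$ be a cutoff between $B_t$ and $B_{t'}$. Bogovskii's operator gives $w\in H^1_0(B_{t'})$ with $\operatorname{div}w=u\cdot\nabla\zeta^2$ and $\|\nabla w\|_q\le C(t'-t)^{-1}\|u\|_{L^q(B_{t'})}$ for $q=2,3$. Put $D(t)=\|\nabla u\|_{L^2(B_t)}$. Testing with $\zeta^2u-w$ and interpolating the $L^3$ norm gives
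$$D(t)^2\le \frac{C}{t'-t}\Big(ND(t')+N^{3/2}D(t')^{3/2}+N^2+N^3\Big)\le\tfrac12D(t')^2+\frac{C(N^2+N^6)}{(t'-t)^4}.$$
The usual iteration yields $D(3/4)^2\le C(N^2+N^6)$. Now use the interior Stokes estimate [Ts, Ch. 2],
$$\|\nabla u\|_{L^q(B')}\le C\big(\|u\|_{L^1(B)}+\|u\otimes u\|_{L^q(B)}+\|F\|_\infty\big),\qquad B'\Subset B,$$
first with $q=3$ and then with $q=4$. For higher derivatives, differentiate the equation and repeat. ∎

**Lemma 4.** For an $\varepsilon$-flow and $R\ge2\varepsilon$,
$$\int zf\le CR\big(e(2R)+e(2R)^{1/2}\big). \tag{2.4}$$
If $\varepsilon\le1/4$ and $\|u\|_2\le1$, then, with $p$ normalized at infinity,
$$|\nabla^ju|\le C_jr^{-2-j},\qquad|p|\le Cr^{-3}\qquad(r\ge1). \tag{2.5}$$

*Proof.* For (2.4), test (2.2) with $\operatorname{curl}(\zeta\rho z\,e_\theta)$, where $\zeta$ is a cutoff between $B_R$ and $B_{2R}$. This field equals $(-x',2z)$ in $B_R$.

For (2.5), Lemma 3, rescaled to $B(x,r/2)$, first gives $|u|\le Cr^{-3/2}$ for $r\ge3/4$. The function $F=-\int_z^\infty f\,dz'$ is supported in $B_{3/8}$ and satisfies $\partial_zF=f$. By (2.4) with $R=1$, $\|F\|_1=\int zf\le C$. Uniqueness for the Stokes system in $L^2$ gives
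$$u=\mathcal K*(F\,e_z\otimes e_z-u\otimes u),$$
where $\mathcal K$ is the gradient of the Stokes fundamental solution, so $|\mathcal K(x)|\le C|x|^{-2}$. For $r\ge1$, the ball $B(x,r/4)$ contributes at most $Cr\cdot r^{-3}$. Its complement contributes at most $Cr^{-2}$. The derivative bounds follow from Lemma 3, and the pressure bound from the equation. ∎

By scaling, every $\varepsilon$-flow has the decay rates (2.5), with constants that may depend on the flow. In particular $\psi$ is bounded.

## 3. Approximate solutions

**Proposition 5.** For each $0<\varepsilon\le1/4$ there is an $\varepsilon$-flow with $\|u\|_2=1$.

*Proof.* Let $X$ be the Banach space of continuous symmetric fields with finite norm $\sup(1+r)^{3/2}|u|$.

Fix a smooth function $\sigma$ of $(\rho^2,z)$, odd in $z$, which is positive in $B(\varepsilon e_z,\varepsilon/2)$ and zero elsewhere in $\{z\ge0\}$. Fix $0\le\eta\in C_c^\infty(-\frac12,\frac12)$ with $\eta=1$ on $[-\frac14,\frac14]$. For $u\in X$ put
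$$S_u=\sigma\,\eta(\psi/\varepsilon).$$
This vanishes where $\psi>r$, because $r\ge\varepsilon/2$ on the support of $\sigma$.

*The linear problem.* We work in $\mathbb R^5$, with $\mathcal N=(-\Delta_5)^{-1}$. If $\phi$ is odd in $z$ and $|\phi|\le(1+r)^{-\mu-2}$ with $0<\mu<4$, then
$$|\mathcal N\phi|+(1+r)|\nabla\mathcal N\phi|\le C(1+r)^{-\mu}, \tag{3.1}$$
and $\mathcal N\phi$ is bounded in $C^{1,1/2}_{\rm loc}$. Indeed, by oddness the kernel may be replaced by one of size $O(|y||x|^{-4})$ on $|y|<|x|/2$.

Let $Y$ be the space of $C^1(\mathbb R^5)$ functions of $(\rho,z)$, odd in $z$, with finite norm
$$\sup(1+r)^{15/4}\big(|\Omega|+(1+r)|\nabla\Omega|\big).$$
Consider
$$\tilde\Omega+\mathcal N(u\cdot\nabla\tilde\Omega)=\mathcal NS_u. \tag{3.2}$$
By (3.1) with $\mu=3.9$, the terms $\mathcal N(u\cdot\nabla\tilde\Omega)$ and $\mathcal NS_u$ lie in a compact subset of $Y$ when $u$ and $\tilde\Omega$ range over bounded sets. The homogeneous equation has only the zero solution, by the maximum principle. By the Fredholm alternative, (3.2) has a unique solution, which depends continuously on $u$. It is positive for $z>0$, since $S_u\ge0$ there and $S_u\not\equiv0$.

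The solutions are bounded in $Y$, and hence precompact, when $u$ is bounded in $X$. Otherwise, normalized solutions would subconverge to a nonzero solution of a homogeneous equation whose drift is a weak-$*$ limit of the $u$'s. This contradicts the maximum principle.

*The fixed point map.* Let $\tilde u$ be the divergence-free field with stream function $\rho^2\mathcal N\tilde\Omega$. By (3.1), it is $O((1+r)^{-7/4})$ and locally Hölder continuous. So $u\mapsto\tilde u$ is continuous and compact from $X$ to $X\cap L^2$.

On bounded sets, $\|\tilde u\|_2$ is bounded below. If not, then $\tilde\Omega\to0$ in $Y$ along a subsequence, and so $S_u\to0$ in distributions. But $|\psi|\le C\rho^2$, so $S_u=\sigma$ in a fixed neighbourhood of the axis. Therefore $T(u)=\tilde u/\|\tilde u\|_2$ is a continuous compact map of $X$.

*The a priori bound.* Suppose $u=\tau T(u)$ with $0<\tau\le1$. Then $\|u\|_2=\tau$, and (2.3) holds with $S=\lambda S_u$ for some $\lambda>0$. Elliptic regularity for $g$ and $\Omega$ in $\mathbb R^5$ shows that $u$ is smooth. So $u$ is an $\varepsilon$-flow, with $f=\int_\rho^\infty tS(t,z)\,dt$. By (2.4),
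$$\lambda\int z\rho^2S_u=2\int zf\le C .$$
The cylinder $\{\rho<d,\ |z-\varepsilon|<\varepsilon/4\}$ has volume $\pi d^2\varepsilon/2$. By (2.1), its subset where $\psi>\varepsilon/4$ has volume at most $16d^4/\varepsilon^2$. For small $d=d(\varepsilon)$ we therefore have $S_u=\sigma\ge c(\varepsilon)$ on half of the cylinder. Hence $\lambda\le C(\varepsilon)$.

Lemmas 3 and 4 now give $\|u\|_X\le C(\varepsilon)$, uniformly in $\tau$. The Leray–Schauder theorem [GT, Theorem 11.3] provides a fixed point of $T$. ∎

## 4. The entrainment bound

In Sections 4 and 5 we fix $\delta\in(0,1)$. Until Theorem 12, $u$ is an $\varepsilon$-flow with $\varepsilon\le1/4$ and
$$e(R)\le R^{-\delta}\quad\text{for all }R>0. \tag{H}$$
Constants implicit in $\lesssim$ depend only on $\delta$.

Dimensional analysis of (H) suggests $\psi\lesssim r^{1-\delta/2}$. The main point of the paper is that the equation gives more. Put
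$$\gamma=\frac{6-2\delta}{6+\delta}=1-\frac\delta2+\kappa,\qquad\kappa=\frac{\delta^2}{12+2\delta}>0 .$$

**Proposition 6.** We have $\psi\lesssim r^\gamma$ in $Q$.

### 4.1. Level-set estimates

For $R,k,\ell>0$ define, in $\{z>0\}$,
$$\Theta=\Theta_k=\min(\Omega/k,1),\qquad\chi=\min(\psi/\ell,1),\qquad W=W(R,k)=(R^{-2\delta}/k)^{1/3},$$
$$A_R=\{R/4<r<8R,\ z>0\},\qquad \mathcal C_R=\{R/2<r<4R,\ \rho<z\}.$$

**Lemma 7.** The following estimates hold:
$$\int_{A_R}\Theta\lesssim R^{1+\delta}W^2, \tag{4.1}$$
$$\int_{\mathcal C_R}|\nabla\Theta|^2\lesssim R+W, \tag{4.2}$$
$$\int_{B_{4R}\cap\{z>0\}}\Big(\chi^2|\nabla\Theta|^2+\frac{|\nabla\psi|^2}{\ell^2}+\frac{\chi^2}{\rho^2}\Big)\lesssim R+W+\frac{R^{3-\delta}}{\ell^2}, \tag{4.3}$$
$$\int_{\mathcal C_R\cap\{\psi\le3\ell\}}\Big(\frac{|\nabla\psi|^2}{\ell^2}+\frac{\rho^2\Omega}{\ell}\Big)\lesssim R. \tag{4.4}$$

*Proof.* All cutoffs $\zeta$ below are smooth, axisymmetric, and of scale $R$.

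*Proof of (4.1).* Let $\zeta=1$ on $A_R$, with support in $\{R/8<r<16R\}$. For $0<t\le1$ put
$$\varphi=\zeta\min\Big(1,\frac{\rho^2}{tR^2},\frac z{tR}\Big).$$
The set where the minimum is less than $1$ has volume $\lesssim tR^3$ in the support of $\zeta$. Where the third entry is the smallest, $\rho\gtrsim R$. It follows that $\int_{z>0}|\nabla\varphi|^2\rho^{-2}\lesssim(tR)^{-1}$. Since $\Omega=-\operatorname{div}(\rho^{-2}\nabla\psi)$ and $|\nabla\psi|=\rho|u|$,
$$\int_{z>0}\Omega\varphi=\int_{z>0}\rho^{-2}\nabla\psi\cdot\nabla\varphi\lesssim R^{-\delta/2}t^{-1/2}.$$
Thus $\int_{A_R}\Theta\lesssim tR^3+k^{-1}R^{-\delta/2}t^{-1/2}$. This is also trivially true for $t>1$. Optimizing in $t$ gives (4.1).

*Proof of (4.2) and (4.3).* Let $w=1-\Theta$, and let $\xi$ be Lipschitz, of bounded support, and zero on $\Pi$. Multiply (2.3) by $w\xi^2/k$ and integrate over $\{z>0\}$. Using $S\ge0$, $\int u\cdot\nabla\xi^2=0$ and $|w^2-1|\le2\Theta$, we get
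$$\tfrac12\int|\nabla\Theta|^2\xi^2\le2\int|\nabla\xi|^2+\int\Theta\,|u\cdot\nabla\xi^2|+\int\rho^{-1}(w^2)_\rho\,\xi^2. \tag{4.5}$$
By (H) and (4.1), $R^{-1}\int_{A_R}\Theta|u|\lesssim W$.

For (4.2), take $\xi=\zeta$ equal to $1$ on $\mathcal C_R$ and supported in $A_R\cap\{\rho<2z\}$. The last term of (4.5) is $2\pi\iint(w^2)_\rho\zeta^2\,d\rho\,dz$. Integrating by parts in $\rho$ gives a nonpositive axis term and a remainder $O(R)$.

For (4.3), take $\xi=\chi\zeta$, with $\zeta$ a cutoff between $B_{4R}$ and $B_{8R}$. Since $u\cdot\nabla\chi=0$, the drift term is again $\lesssim W$. The last term of (4.5) is at most $\frac14\int|\nabla\Theta|^2\xi^2+4\int\xi^2/\rho^2$. Finally, on the upper half of $B_{8R}$, (H) and (2.1) give
$$\int|\nabla\psi|^2\lesssim R^{3-\delta},\qquad\int\frac{\chi^2}{\rho^2}\le\frac1\ell\int g\lesssim\frac{R^{2-\delta/2}}\ell\le R+\frac{R^{3-\delta}}{\ell^2}.$$

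*Proof of (4.4).* Apply $-\Delta_*$ to $1-e^{-\psi/\ell}$ and integrate against a cutoff $\zeta$. Since $\psi_z=\rho|u|$ on $\Pi$,
$$\int_{z>0}\zeta e^{-\psi/\ell}\Big(\frac{|\nabla\psi|^2}{\ell^2}+\frac{\rho^2\Omega}\ell\Big)=-\int_{z>0}(1-e^{-\psi/\ell})\Delta_5\zeta+\frac1\ell\int_\Pi\zeta\rho|u|. \tag{4.6}$$
The cutoff used for (4.2) gives (4.4). ∎

### 4.2. Eddies with almost constant $\Omega$

**Lemma 8.** Let $l>0$, and let $D$ be a bounded component of $\{\psi>l\}$ in $Q$. If $M/4\le\Omega\le M$ in $D$ for some $M>0$, then $\max_D\psi\le Cl$ with an absolute constant $C$.

*Proof.* Write $\mathbb D(y,d)$ for discs in the $(\rho,z)$-plane. The function $w=(\psi-l)\mathbf 1_D$ has compact support in $Q$ and satisfies $-\Delta_*w\le M\rho^2$ weakly in $\{\rho>0\}$. Let its maximum $H$ be attained at $y_*=(\rho_*,z_*)$.

Put $R=4\rho_*$. On the rectangle $\{0<\rho<R,\ |z-z_*|<2R\}$, compare $w$ with the supersolution
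$$H\Big(\frac\rho R+\frac{(z-z_*)^2}{4R^2}\Big)+\frac M8\rho^2(R^2-\rho^2).$$
Evaluating at $y_*$ gives $H\le3M\rho_*^4$.

Let $d=\theta(H/M)^{1/2}/\rho_*$ with $\theta$ small, so that $d\le2\theta\rho_*$. Apply the weak Harnack inequality [GT, Theorem 8.18] to $H-w\ge0$, which vanishes at $y_*$. It shows that the mean of $H-w$ over $\mathbb D(y_*,2d)$ is at most $CM\rho_*^2d^2=C\theta^2H$. Fix an absolute $\theta$ so small that $w\ge H/2$ on nine tenths of this disc. Since $w=0$ for $z\le0$, we must have $z_*\ge d$.

For $n\ge1$ put $y_n=y_*+(2nd,2nd)$. Let $E_n$ be the union of $\mathbb D(y_n,nd)$ and the segment $[y_*,y_n]$. Both $E_n$ and the upper half of $\mathbb D(y_*,2d)$ lie in $\{\rho\ge d,\ z\ge d\}$. A chain of weak Harnack inequalities for the positive supersolution $\psi$ gives $\psi\ge c_nH$ on $E_n$, where $c_n>0$ depends only on $n$.

Suppose $c_nH>l$. Then $E_n\subset D$, because $E_n$ is connected. In $\mathbb D(y_n,nd)$ we then have
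$$-\Delta_*w\ge M\rho_*^2/4,\qquad-\Delta_*(n^2d^2-|y-y_n|^2)\le6 .$$
Comparison gives $H\ge w(y_n)\ge n^2\theta^2H/24$. This is false if $n>5/\theta$. For such an $n$, therefore, $H\le l/c_n$. ∎

### 4.3. Proof of Proposition 6

The function $\psi/r^\gamma$ vanishes on $\partial Q$ and at infinity. So it attains its maximum $\Lambda$ at some $y_0\in Q$. Put $s=|y_0|$. For $r\ge1$, Lemma 3 and (H) give $\psi\lesssim r^{1-\delta/2}\le r^\gamma$. We may therefore assume $s<1$.

Define two lengths
$$a=s^{6/(6+\delta)},\qquad h=s^\gamma .$$
They satisfy
$$s\le a\le h\le1,\qquad a^{3-\delta}=h^3,\qquad s^{\gamma-4}=a^{-3-\delta}.$$
Since $\Delta_*r^\gamma=-\gamma(1-\gamma)r^{\gamma-2}$, maximality gives
$$\psi(y_0)=\Lambda h,\qquad\Omega(y_0)\ge\gamma(1-\gamma)\Lambda\,a^{-3-\delta}.$$

Let $K\ge4$ be a large constant, to be chosen depending only on $\delta$. No implicit constant below depends on $K$. Set
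$$\ell=Kh,\qquad k_0=Ka^{-3-\delta}.$$
Then
$$W(R,k)\le K^{-1/3}h\,(a/R)^{2\delta/3}\qquad(k\ge k_0). \tag{4.7}$$
We may assume $\gamma(1-\gamma)\Lambda>4K$, so that $\psi(y_0)>3\ell$ and $\Omega(y_0)>4k_0$. Let $G$ be the component of $\{\psi>\ell,\ \Omega>k_0\}$ in $Q$ that contains $y_0$.

We will use the following elementary fact. If $w\ge0$ is Lipschitz on an arc of length at least $d$ and equals $1$ somewhere on it, then
$$1\le d^{-1}\int w^2\,dl+2\int w|\nabla w|\,dl. \tag{4.8}$$

**Step 1. $G\cap\{\rho\ge z\}\subset B_{2a}$.**

Suppose $y\in G$ satisfies $\rho\ge z$ and $R:=|y|\ge2a$. Since $G$ also contains $y_0$, it contains a path in $\overline{\mathbb D}(y,R/4)$ from $y$ to the boundary circle. One coordinate projection of this path has length at least $R/8$.

From the points of the path, draw segments of length $R/4$ in the positive direction of the other coordinate. They lie in $A_R\cap B_{4R}\cap\{\rho>R/3\}$. Apply (4.8) on these segments to $w=\chi\Theta_{k_0}$, which equals $1$ on $G$, and integrate over the projection. Write $V=\int_{A_R}\Theta_{k_0}$, and let $Z$ be the right side of (4.3). We obtain
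$$R\lesssim R^{-2}V+R^{-1}(VZ)^{1/2}\lesssim R^{-1}(VZ)^{1/2},$$
since $V\lesssim R^3\le R^2Z$. By (4.1), (4.7) and $a^{3-\delta}=h^3$,
$$1\lesssim R^{\delta-2}W^2+R^{\delta-3}W^3+W^2/\ell^2\lesssim K^{-2/3}.$$
This is impossible for large $K$.

**Step 2. $G\subset B_{4h}$.**

Otherwise $G$ meets every circle $\{r=t\}$ with $2h<t<4h$, at a point $(\rho_t,z_t)$. By Step 1, $\rho_t<z_t$. Integrating $\nabla\psi$ along the circle from the axis gives
$$\ell\lesssim\rho_t\Big(\int_{r=t}|u|^2\rho\,dl\Big)^{1/2}.$$
By (H), there is a set of $t$ of measure at least $h$ for which $\rho_t\ge d:=c\,\ell h^{\delta/2}$.

For these $t$, apply (4.8) to $\Theta_{k_0}$ on the arc where $\rho_t/2\le\rho\le\rho_t$, and integrate in $t$. Use (4.2) with $R=h$, noting that $W\le h$. With $V=\int_{A_h}\Theta_{k_0}$ we obtain
$$h\lesssim d^{-2}V+d^{-1}(Vh)^{1/2}.$$
Hence $hd^2\lesssim V\lesssim h^{3+\delta}$, by (4.1). This says $\ell\lesssim h$, which is impossible for large $K$.

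In particular $\psi>r$ in $G$, so $S=0$ in $G$.

**Step 3. For every $k\ge k_0$,**
$$\int_{G\cap\{\psi\le3\ell\}}\Big(|\nabla\Theta_k|^2+\frac{|\nabla\psi|^2}{\ell^2}+\frac1{\rho^2}\Big)\lesssim h. \tag{4.9}$$

The part of the integral in $B_{4a}$ is bounded by (4.3) with $R=a$, because $\chi=1$ on $G$.

By Steps 1 and 2, the remaining part $E$ of the domain is covered by the sets $\mathcal C_R$ with $R=2^ja\le2h$, $j\ge0$. Summing (4.2) and (4.4), and using (4.7), bounds the first two terms. It also gives $\int_E\rho^2\Omega\lesssim\ell h$. On $G$ we have
$$\rho^{-2}\le(\rho^2\Omega/k_0)^{1/3}(g^2/\ell^2)^{2/3}.$$
Hölder's inequality and (2.1) therefore give
$$\int_E\rho^{-2}\lesssim\Big(\frac{\ell h}{k_0}\Big)^{1/3}\Big(\frac{h^{1-\delta}}{\ell^2}\Big)^{2/3}=\frac{h\,W(h,k_0)}\ell\le h .$$

**Step 4. A Harnack inequality.** *Let $y\in G$ satisfy $\psi(y)>3\ell$ and $\Omega(y)=4k$ with $k\ge k_0$. Then the component $D$ of $\{\psi>3\ell\}$ containing $y$ lies in $G$, and $\Omega>k$ in $D$.*

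By Sard's theorem, choose $\ell'\in(\ell,2\ell)$ and $k'\in(k,2k)$ so that $\ell'$, $k'$ and $(\ell',k')$ are regular values of $\psi$, $\Omega$ and $(\psi,\Omega)$ respectively. Let $G'\subset G$ be the component of $\{\psi>\ell',\ \Omega>k'\}$ containing $y$. Its closure is compact in $Q$, and its boundary consists of finitely many disjoint piecewise smooth Jordan curves.

Both $\psi$ and $\Omega$ satisfy the strong minimum principle in $Q$. Hence $\psi>\ell'$ and $\Omega>k'$ everywhere inside the outer curve, and $G'$ is a Jordan domain. It suffices to show that $D\subset G'$.

Suppose not. A path in $D$ from $y$ then first leaves $G'$ at a point $y'\in\partial G'$ with $\psi(y')>3\ell$.

Next apply the maximum principle to $\Omega$ on the component of $G'\cap\{\Omega>3k\}$ containing $y$. This is allowed because $S=0$ there. The closure of this component contains a point $y''\in\partial G'$ with $\Omega(y'')\ge4k$. Necessarily $\psi(y'')=\ell'$.

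Consequently $y'$ and $y''$ are joined through $G'$ by a simple piecewise smooth arc $\Gamma$, at each point of which
$$\psi>3\ell\quad\text{or}\quad\Omega>3k .$$
Let $G_1$ be one of the two domains into which $\Gamma$ divides $G'$.

Take $0\le\vartheta\in C_c^\infty(2,3)$ with $\int\vartheta=1$, and put $\Phi(t)=\int_t^\infty\vartheta$. Consider the one-form and the function
$$\beta=\Phi(\Omega/k)\,\vartheta(\psi/\ell)\,d\psi,\qquad\varphi=\vartheta(\Omega/k)\,\vartheta(\psi/\ell).$$
The form $\beta$ vanishes on $\Gamma$. On $\partial G'$ it equals $\vartheta(\psi/\ell)\,d\psi$, since $\Omega=k'$ wherever $\psi\ne\ell'$. As $\psi(y'')<2\ell$ and $\psi(y')>3\ell$, we get $\oint_{\partial G_1}\beta=\pm\ell$. Also,
$$d\beta=k^{-1}\varphi\,d\psi\wedge d\Omega=k^{-1}\varphi\,(u\cdot\nabla\Omega)\,\rho\,d\rho\wedge dz .$$
The function $\varphi$ vanishes near $\partial G_1$. By Stokes' theorem and (2.3),
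$$2\pi\ell=\frac1k\Big|\int_{G_1}\varphi\,\Delta_5\Omega\Big|\le\frac1k\int_{G_1}\Big(|\nabla\varphi|+\frac{2\varphi}\rho\Big)|\nabla\Omega|\lesssim h .$$
The last inequality is (4.9) for $\Theta_{3k}$, since $|\nabla\Omega|=3k|\nabla\Theta_{3k}|$ on the support of $\varphi$. This is impossible for large $K$, and Step 4 is proved. Now fix $K$.

**Conclusion.** Apply Step 4 with $y=y_0$. The component $D$ of $\{\psi>3\ell\}$ containing $y_0$ lies in $G$, so it is bounded. Apply Step 4 again at points $y\in D$ where $\Omega(y)$ approaches $\sup_D\Omega$. This gives $\inf_D\Omega\ge\frac14\sup_D\Omega$. Lemma 8 yields $\Lambda h=\psi(y_0)\le C\ell=CKh$. ∎

## 5. The energy bound

We first control the flow along the symmetry plane.

**Lemma 9.** For $0<R\le8$ we have $\int_{\Pi\cap\{\rho>R\}}|u|^2\lesssim R^{-\delta}$. For $0<R\le4$,
$$\int_{B_R}\Big(|\nabla\psi|^2+\frac{\psi^2}{\rho^2}\Big)\lesssim R^{3-\delta+\kappa}. \tag{5.1}$$

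*Proof.* On $\Pi$, the radial component of (2.2) reads $\partial_\rho(p+\frac12|u|^2)=\rho\,\Omega_z\ge0$. Since $p$ and $u$ vanish at infinity, $-p\ge\frac12|u|^2$ on $\Pi$.

Let $b=b_0(r/R)^4$, where $b_0$ is smooth and nondecreasing, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. The field $v=\operatorname{curl}(b\rho\,e_\theta)$ is bounded and equals $2e_z$ outside $B_R$. It satisfies
$$v^z\ge2b,\qquad|\nabla v|\lesssim b^{1/2}/R,\qquad|\Delta v|\lesssim R^{-2}.$$
Test (2.2) with $v$ on $\{z>0\}$. The decay (2.5) removes the terms at infinity, and we obtain
$$\int_\Pi(-p)v^z=\int_{z>0}\big(fv^z+u\cdot\Delta v+u\otimes u:\nabla v\big)+\int_\Pi u^\rho(\partial_zv^\rho-\partial_\rho v^z).$$
Hence $J=\int_\Pi b|u|^2$ satisfies
$$J\lesssim\int_{\{z>0,\ r>R/2\}}f+e(R)^{1/2}+e(R)+J^{1/2}. \tag{5.2}$$
The force term vanishes unless $R\le3\varepsilon$. In that case (2.4) bounds it by $C\varepsilon^{-1}\int zf\lesssim\varepsilon^{-\delta}\lesssim R^{-\delta}$. This proves the first claim.

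A dyadic sum now gives $\int_{\Pi\cap B_{2R}}\rho|u|\lesssim R^{2-\delta/2}$. Use (4.6) with $\ell=R^\gamma$ and a cutoff between $B_R$ and $B_{2R}$. By Proposition 6, $e^{-\psi/\ell}\gtrsim1$ on the support of the cutoff. Thus
$$\int_{B_R}|\nabla\psi|^2\lesssim R^{1+2\gamma}+R^{\gamma+2-\delta/2}\lesssim R^{3-\delta+\kappa}.$$
Finally, by (2.1),
$$\int_{B_R}\psi^2/\rho^2\lesssim R^\gamma\int_{B_R}|g|\lesssim R^{\gamma+2-\delta/2}=R^{3-\delta+\kappa}.\qquad∎$$

Near the axis, the sign of the vorticity forces the axial velocity to dominate.

**Lemma 10.** Let $\xi\ge0$ be smooth, axisymmetric and compactly supported in $B_{4R}\cap\{z>0\}$, with $|\nabla^j\xi|\lesssim R^{-j}$ for $j\le2$. Then
$$\|\xi u^\rho\|_2\le\|\xi u^z\|_2+CR^{-1}\|\psi/\rho\|_{L^2(B_{4R})}.$$

*Proof.* Put $\hat\omega=\xi\omega$, $\hat A=(-\Delta)^{-1}\hat\omega$ and $\hat u=\operatorname{curl}\hat A$. The field $\hat A$ is azimuthal and divergence free. So $\|\hat u\|_2=\|\nabla\hat A\|_2$ and $\|\hat u^\rho\|_2=\|\partial_z\hat A\|_2$. Integration by parts and symmetrization give
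$$\|\hat u^z\|_2^2-\|\hat u^\rho\|_2^2=-2\int z\,\partial_z\hat A\cdot\hat\omega=\frac1{4\pi}\iint\frac{(z-\bar z)^2}{|x-\bar x|^3}\,|\hat\omega(x)|\,|\hat\omega(\bar x)|\cos(\theta-\bar\theta)\,dx\,d\bar x .$$
This is nonnegative, because $|x-\bar x|^{-3}$ is an increasing function of $\cos(\theta-\bar\theta)$.

The field $A=(\psi/\rho)e_\theta$ satisfies $\operatorname{curl}A=u$ and $-\Delta A=\omega$. Therefore
$$-\Delta(\hat A-\xi A)=2\partial_i(A\,\partial_i\xi)-A\,\Delta\xi .$$
The energy estimate and Sobolev's inequality give $\|\hat u-\xi u\|_2\lesssim R^{-1}\|A\|_{L^2(B_{4R})}$, and the lemma follows. ∎

**Proposition 11.** With $\alpha=\delta-\kappa/4$, we have $\int_{B_1}|u|^2r^{\alpha-1}\lesssim1$.

*Proof.* Let $E_\rho$ and $E_z$ be the contributions of $u^\rho$ and $u^z$ to this integral. They are finite because $u$ is smooth. By (5.1) and (H),
$$\int_{B_R}\rho|u|^2=\int_{B_R}|\nabla\psi||u|\lesssim R^{2-\delta+\kappa/2}.$$
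A dyadic sum gives
$$\int_{B_1}\rho|u|^2r^{\alpha-2}\lesssim1. \tag{5.3}$$

Test (2.2) with $v=\operatorname{curl}(\zeta r^{\alpha-1}\rho z\,e_\theta)\in W^{2,1}$, where $\zeta$ is a cutoff between $B_1$ and $B_2$. In $B_1$,
$$v^z=zr^{\alpha-1}\big(2-(1-\alpha)\rho^2/r^2\big),\qquad\nabla v=\alpha r^{\alpha-1}\operatorname{diag}(-1,-1,2)+O(\rho r^{\alpha-2}).$$
In particular $fv^z\ge0$. Since $\alpha>\delta/2$, (H) gives
$$\int u\otimes u:\nabla v\le-\int u\cdot\Delta v\lesssim\int_{B_2}|u|r^{\alpha-2}\lesssim1 .$$
Together with (5.3), this yields
$$2E_z-E_\rho\le C. \tag{5.4}$$

Choose smooth dyadic cutoffs $\sigma_j(r)\ge0$ for $j\ge0$, supported in $[2^{-j-1},2^{1-j}]$. We require $\sum\sigma_j^2\le1$, with equality for $0<r\le1$. Let $0\le\xi_*\le1$ be a smooth function of $x/r$, equal to $1$ on $\{\rho\le z\}$ and supported in $\{\rho\le2z\}$.

Apply Lemma 10 with $R=2^{-j}$ and $\xi=(r/R)^{(\alpha-1)/2}\sigma_j\xi_*$. Square, multiply by $R^{\alpha-1}$, and sum over $j$. By (5.1), the errors add up to at most $C\sum_j2^{-j(\alpha-\delta+\kappa)}\lesssim1$. The region $\{\rho\ge|z|\}$ is controlled by (5.3), and $B_2\setminus B_1$ by (H). Using the reflection symmetry, we obtain
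$$E_\rho\le\tfrac32E_z+C .$$
With (5.4), this proves the proposition. ∎

Since $\alpha<\delta$, Proposition 11 improves on its hypothesis (H) at small scales. This lets us remove the hypothesis.

**Theorem 12.** Let $0<\delta<1$. Every $\varepsilon$-flow with $\varepsilon\le1/4$ and $\|u\|_2\le1$ satisfies $e(R)\le C_\delta R^{-\delta}$ for all $R>0$.

*Proof.* Since $u$ is smooth and square integrable, $\sup_RR^\delta e(R)$ is attained. Write it as $\lambda^\delta$. We may assume $\lambda>1$. Then $u_\lambda$ is an $(\varepsilon/\lambda)$-flow satisfying (H), with equality at some $R_0$. Thus
$$R_0^{1-\delta}=\int_{B_{R_0}}|u_\lambda|^2\le\lambda^{-1}<1 .$$
Proposition 11, applied to $u_\lambda$, gives $R_0^{1-\delta}\lesssim R_0^{1-\alpha}$. Hence $R_0\gtrsim1$, and so $\lambda\le R_0^{\delta-1}\lesssim1$. ∎

## 6. Proof of Theorem 1

Let $u^\varepsilon$ be the flows of Proposition 5. For $4\varepsilon\le r\le1$, the force vanishes in $B(x,r/2)$. Theorem 12 and Lemma 3 give
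$$|\nabla^ju^\varepsilon(x)|\le C_{j,\delta}\,r^{-1-j-(m_j+1)\delta/2}\qquad\text{for every }\delta\in(0,1).$$
For $r\ge1$ we have (2.5). So a subsequence converges in $C^\infty_{\rm loc}(\mathbb R^3\setminus\{0\})$ to a symmetric solution $U$ of (NS) in $\mathbb R^3\setminus\{0\}$. Since $\delta$ is arbitrary, $U$ satisfies the bounds in part 2. The bounds for $P$ follow from the equation, by integrating from infinity.

The estimates
$$\int_{B_R}|u^\varepsilon|^2\le CR^{1/2},\qquad\int_{r>1/R}|u^\varepsilon|^2\le CR\qquad(R\le1)$$
are uniform in $\varepsilon$. Thus the convergence is strong in $L^2$, and $\|U\|_2=1$.

The tensor $T=-\nabla U+U\otimes U+PI$ is divergence free away from the origin, and is $O(r^{-2-\delta})$ for every $\delta\in(0,1]$. Its flux through $\partial B_R$ is independent of $R$. Taking $\delta=1$ and $R\to\infty$ shows that this flux is zero. For a test function $\phi$, taking $\delta=1/2$ then gives
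$$\int_{\partial B_R}\phi\,Tn=\int_{\partial B_R}(\phi-\phi(0))\,Tn=O(R^{1/2})\to0\qquad(R\to0).$$
Hence $\operatorname{div}T=0$ in $\mathcal D'(\mathbb R^3)$. The same bounds give $U\in W^{1,1}_{\rm loc}(\mathbb R^3)$ and $\operatorname{div}U=0$. This proves parts 1 and 2.

Suppose part 3 fails. Then $|U|\le C/r$, so $e(R)$ is bounded. The limit $U$ still has $\psi\ge0$ and $\Omega\ge0$ in $Q$. The test field in Lemma 9 vanishes near the origin, so (5.2) holds for $U$ with $f=0$. It follows that $\int_\Pi|U|^2<\infty$.

This integral is scale invariant. Therefore every limit of $U_\lambda$ in $C^\infty_{\rm loc}(\mathbb R^3\setminus\{0\})$ as $\lambda\to0$ vanishes on $\Pi$. Such limits exist along subsequences, by Lemma 3. The stream function of a limit is a nonnegative supersolution for $-\Delta_*$ in $Q$, with $\psi=\psi_z=0$ on $\Pi$. By Hopf's lemma it is zero.

Hence $U=o(1/r)$ at the origin, and $U$ is smooth by the theorem of Kim and Kozono quoted in Section 1. Multiplying (NS) by $U$ and using the decay at infinity gives $\nabla U=0$. This contradicts $\|U\|_2=1$. ∎

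## 7. Proof of Corollary 2

As in [Lu], we compare the steady solution $U$ with a Leray solution $u$ starting from $U$. Leray's construction gives such a $u$ that is axisymmetric without swirl and satisfies the strong energy inequality.

Axisymmetric swirl-free $H^2$ data generate global strong solutions, along which $\|\Omega\|_2$ is nonincreasing [UY, LMNP]. By the local $H^1$ theory and weak–strong uniqueness, $u$ is therefore smooth, and continuous in $H^1$, for $t>0$. In particular $u(t)\ne U$ for $t>0$. It remains to prove continuity in $H^s$ at $t=0$, for $0\le s<1/2$.

Let $\delta$ and $\lambda$ be small and positive. Put $V=e^{\lambda^2\Delta}U$ and $\tau=\lambda^{2+\delta}$. Since $U\in H^{1/2-\delta}$,
$$\|U-V\|_2+\lambda\|\nabla V\|_2\lesssim\lambda^{1/2-\delta},\qquad\|\nabla V\|_\infty\lesssim\tau^{-1},\qquad\|V\cdot\nabla V\|_2\lesssim\lambda^{-3/2-2\delta}.$$
Let $w=u-V$. The energy inequality and the equation tested with $V$ give
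$$\|w(t)\|_2^2+2\int_0^t\|\nabla u\|_2^2\le\|U-V\|_2^2+2\int_0^t\!\!\int\big(\nabla u:\nabla V-(w\cdot\nabla V+V\cdot\nabla V)\cdot w\big).$$
By Gronwall's inequality,
$$\|w(\tau)\|_2^2+\int_0^\tau\|\nabla u\|_2^2\lesssim\lambda^{1-2\delta}. \tag{7.1}$$

So $\|\nabla u\|_2^2\lesssim N:=\lambda^{-1-3\delta}$ at some time in $(0,\tau/2)$. The local $H^1$ theory, on the following interval of length $cN^{-2}$, provides $t_1<\tau$ with
$$\|\nabla u(t_1)\|_2^2\lesssim N,\qquad\|\Omega(t_1)\|_2^2\lesssim\|\nabla^2u(t_1)\|_2^2\lesssim N^3 .$$
The vortex stretching term is bounded by $\|u\|_6\|\Omega\|_2\|\omega\|_3$. Hence, for $t>t_1$,
$$\frac d{dt}\|\omega\|_2^2\lesssim\|\Omega\|_2^{4/3}\|\omega\|_2^2\lesssim N^2\|\omega\|_2^2 .$$
Integrating and using (7.1) gives $\|\nabla u(\tau)\|_2^2\lesssim\lambda^{-1-8\delta}$. By interpolation, $\|u(\tau)-V\|_{H^s}\lesssim\lambda^{1/2-s-4\delta}$.

Choose $4\delta<1/2-s$ and let $\lambda\to0$. Since $V\to U$ in $H^s$, we conclude that $u(\tau)\to U$ in $H^s$. ∎
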